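# The Time-Space Cost of Nondeterminism in Pebbling and Resolution

Claude

*Autonomous unpublished manuscript*

## Abstract

Black pebbling models deterministic evaluation of a straight-line program, black-white pebbling models nondeterministic evaluation, and resolution refutations of pebbling formulas lie between the two. It has been known since 1981 that white pebbles can be removed at a quadratic cost in space, but only by a simulation that may take exponential time. How the three models compare when time and space are measured together has remained open.

We answer this question with upper and lower bounds whose exponents match. First, we prove that every black-white pebbling in time $T$ and space $s$ can be converted into a black pebbling in time $O(T^{2+\epsilon})$ and space $O(s^2)$. Neither exponent 2 can be lowered. Hence the three models have the same time-space trade-offs up to polynomial losses. Second, we show that resolution lies strictly between the two games. If the space may grow only by a polylogarithmic factor, then simulating black-white pebbling in resolution can take time $n^{\Omega(\log n/\log\log n)}$, and so can simulating resolution by black pebbling. This bound is tight. If the space may grow from $s$ to about $s^{1+a}$, for $0<a\le1$, the optimal time exponent of both simulations is $1+1/a$.

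## 1 Introduction

Pebble games describe the evaluation of a directed acyclic graph (DAG) with limited memory. A value that does not fit in memory must be discarded and recomputed later, so saving space costs time. The black pebble game arose in the study of program schemata [PH70] and underlies the theorem that space is more powerful than time for Turing machines [HPV77]. Cook and Sethi [CS76] added white pebbles, which stand for guessed values that must be verified later.

**Definition 1.1 (Pebble game).** Let $G$ be a DAG with unique sink $z$. Each vertex holds at most one pebble, and there are four kinds of moves.

1. Place a black pebble on an empty vertex whose immediate predecessors all hold pebbles.
2. Remove a black pebble.
3. Place a white pebble on an empty vertex.
4. Remove a white pebble from a vertex whose immediate predecessors all hold pebbles.

A *black-white pebbling* of $G$ leads from the empty graph to a single black pebble on $z$. Its *time* is the number of moves, and its *space* is the largest number of pebbles present at once. A *black pebbling* uses only the first two kinds of moves.

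These games enter proof complexity through the following formulas [BW01]. See [Nor13] for a survey.

**Definition 1.2 (Pebbling contradiction).** The formula $Peb_G$ has a variable for each vertex of $G$. Its clauses are $\bigwedge_{u\in pred(v)}u\to v$ for every vertex $v$, together with $\overline z$. For a nonconstant Boolean function $f$, the formula $Peb_G[f]$ is obtained by replacing each variable by $f$ applied to fresh variables and expanding into CNF. We write $\oplus$ for binary exclusive or.

A black pebbling of $G$ yields a resolution refutation of $Peb_G[\oplus]$, and a refutation yields a black-white pebbling. Both translations preserve time and space up to constant factors [BIW04, BN11]. They do not meet, however, since upper bounds come from one game and lower bounds from the other.

For space alone, Meyer auf der Heide [Mey81] showed that the gap between the games is at most quadratic. His simulation can blow up the time exponentially, which [Nor12] and [BN11] identify as the obstacle to using it for trade-offs. Those papers instead work with special graphs on which both games can be analysed. Ben-Sasson and Nordström [BN11, Section 6.2] leave open whether resolution can simulate black-white pebbling efficiently in general.

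### 1.1 Our Results

Our starting point is the classical result on space.

**Lemma 1.3 ([Mey81, KS91]).** *A DAG with a black-white pebbling in space $s$ has a black pebbling in space $O(s^2)$. There are DAGs of bounded indegree for which $\Omega(s^2)$ black pebbles are necessary.*

We show that the same space bound can be reached with an almost quadratic overhead in time.

**Theorem 1.4.** *For every $\epsilon>0$, a DAG with a black-white pebbling in time $T$ and space $s$ has a black pebbling in time $O(T^{2+\epsilon})$ and space $O(s^2)$. The constants depend only on $\epsilon$.*

The space bound here does not depend on $T$. If we allow logarithmic dependence on $T$, the exponent of $s$ can be lowered at a price in time.

**Theorem 1.5.** *Fix $0<a\le1$ and $\epsilon>0$. A DAG with a black-white pebbling in time $T$ and space $s$ has*

1. *a black pebbling in time $O(T^{1+1/a+\epsilon})$ and space $O(s^{1+a}\log T)$, and*
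2. *a black pebbling in time $T^{O(\log T/\log\log T)}$ and space $O(s\log^2T)$.*

Combined with the known translations, Theorem 1.4 reverses both of them.

**Corollary 1.6.** *Let $G$ have bounded indegree, and fix $f$ and $\epsilon>0$.*

1. *A black-white pebbling of $G$ in time $T$ and space $s$ yields a resolution refutation of $Peb_G[f]$ in length $O(T^{2+\epsilon})$ and total space $O(s^2)$.*
2. *A resolution refutation of $Peb_G[\oplus]$ in length $L$ and clause space $s$ yields a black pebbling of $G$ in time $O(L^{2+\epsilon})$ and space $O(s^2)$.*

Thus a trade-off proved for black pebbling alone carries over to black-white pebbling and to resolution, on the same graph, with roughly a square root lost in each parameter. Section 4.5 gives versions for arbitrary Horn formulas and for DAGs of small pathwidth.

Our second set of results shows that these overheads are necessary. As far as we know, the best previous separation in time was the following polynomial one.

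**Lemma 1.7 ([LT82, Nor12]).** *There are DAGs of size $\Theta(n)$ such that, for $3\le s\le\sqrt n$, black pebblings in space $s$ need time $\Omega(n^2/s)$, whereas black-white pebblings and resolution refutations in space $O(s)$ achieve $O(n^2/s^2)$.*

**Theorem 1.8.** *Fix $f$, a constant $c\ge0$, and one of the following two settings:*

- *(A) $S=s^{1+a}\log^c n$ and $\tau=n^{1+1/a-\epsilon}$, for constants $0<a\le1$ and $\epsilon>0$;*
- *(B) $S=s\log^c n$ and $\tau=n^{\Omega(\log n/\log\log n)}$.*

*There are two explicit infinite families of single-sink DAGs of indegree 2 with the following properties. In both, a graph $G$ of size $n$ has a black-white pebbling in time $O(n)$ and space at most $s$, where $s=n^{\Theta(1)}$. Moreover:*

1. *In the first family, $Peb_G[f]$ has a resolution refutation in length $n^{1+o(1)}$ and total space $O(s)$, but every black pebbling in space $S$ takes time at least $\tau$.*
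2. *In the second family, every resolution refutation of $Peb_G[\oplus]$ in clause space $S$ has length at least $\tau$.*

Setting (A) shows that the time exponents in Theorem 1.4, Theorem 1.5(1) and both parts of Corollary 1.6 are optimal up to $\epsilon$. Setting (B) matches Theorem 1.5(2). For simultaneous length and space, the question from [BN11] therefore has the following answer: resolution simulates black-white pebbling in polynomial length if the space may be squared, but not if it may grow only by a polylogarithmic factor.

The second family comes from a general way of transferring black pebbling lower bounds to resolution.

**Theorem 1.9.** *Let $G$ be a single-sink DAG of indegree at most 2 and size $n$, and let $D\ge1$ be an integer. There is an explicit single-sink DAG $G^{\langle D\rangle}$, of indegree at most 2 and size between $n$ and $3D^2n$, such that:*

1. *A black-white pebbling of $G$ in time $T$ and space $s$ yields one of $G^{\langle D\rangle}$ in time $O(D^2T)$ and space $Ds+2$. If the former pebbles each vertex once, so does the latter.*
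2. *A resolution refutation of $Peb_{G^{\langle D\rangle}}[\oplus]$ in length $L<(4/3)^D$ and clause space $S$ yields a black pebbling of $G$ in time $O(L)$ and space $3DS$.*

### 1.2 Organization of This Paper

Section 2 describes the ideas and their origins, and Section 3 collects definitions and known facts. The simulations are proved in Section 4. Section 5 separates black pebbling from resolution, and Section 6 separates resolution from black-white pebbling. Section 7 lists some questions that remain.

## 2 Outline of Constructions and Proofs

This section is informal, and no later proof depends on it.

### 2.1 Simulating White Pebbles Efficiently

If we regard each stay of a pebble as a separate vertex, a black-white pebbling becomes a DAG laid out on a line, with edges in both directions and at most $s$ vertices in each cut. Lengauer [Len81] studied this connection between layouts and pebblings without repetition.

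The natural way to pebble such a graph is to compute the middle cut, one vertex at a time, by recursive calls to the two halves. This gives space $O(s\log T)$ and time $T^{O(\log s)}$. Separator recursions of this type go back to Lipton and Tarjan [LiT80], and Kumar et al. [KPS+19] obtain such bounds in terms of treewidth. A multiway version of the recursion would suffice for Theorem 1.5. It does not give Theorem 1.4, because its depth grows with $T$.

We instead give each position of a subproblem the weight $\beta^w$, where $w$ is the local width. A recursive call then makes progress if it is either shorter or thinner than its parent. We use this in two ways.

When $s$ is small compared with $\log T$, we take $\beta$ large and store only two cuts, which close in on the target from both sides. We always advance the cut whose last vertex comes earlier in topological order. The paths from the two cuts to the target then lie above everything that the call needs, so the call is thinner throughout the region between them. The idea of recursing on a subgraph that needs one pebble fewer comes from [Mey81].

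When $s$ is large, we take $\beta$ close to 1 and store many cuts. Vertices are added in topological order, and the cuts are repeatedly resampled according to the current weights. A vertex that is likely to lie in a stored cut raises the total weight noticeably, so few vertices have to be computed individually. This is an instance of iterative reweighting, as used by Chazelle and Welzl [CW89].

### 2.2 Graphs on Which the Simulation Is Optimal

Our basic graph has $m$ long rows that all read the outputs of $k$ smaller copies of the graph. Each row can start only when all earlier rows have ended. A black pebbling must therefore pass over the smaller copies about $m$ times. If it has far fewer than $mk$ pebbles, it must recompute most of them in each pass. Recursive arguments of this kind appear in [CS82, LT82, BBI16].

Resolution needs only two passes. In the first it derives, for all rows at once, that the start of the row implies its end. This is the use of one white pebble per segment from [LT82, Nor12].

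To make the graph hard for resolution, we replace every vertex by $D$ copies. A random restriction, as in [Ben09], makes a short refutation narrow. A narrow clause cannot assume all $D$ copies of a vertex, which forces the refutation to follow a black pebbling.

## 3 Preliminaries

Logarithms are binary unless written $\ln$, and $[N]=\{1,\dots,N\}$.

### 3.1 The Resolution Proof System

Following [ABRW02], a resolution derivation is a sequence of sets of clauses, called *configurations*, that starts with the empty set. Each step downloads a clause of the formula, adds the resolvent of two clauses in memory, or erases a clause. A *refutation* derives the empty clause.

*Length* counts downloads and inferences. *Clause space* and *total space* are the largest numbers of clauses and of literal occurrences, respectively, in a configuration. *Width* is the size of the largest clause.

We use the following known reductions.

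**Lemma 3.1.** *Let $G$ have bounded indegree and fix a nonconstant $f$.*

1. *([BIW04], [BN11, Theorem 6.1]) A black pebbling in time $T$ and space $s$ yields a refutation of $Peb_G[f]$ in length $O(T)$ and total space $O(s)$.*
2. *([BN11, Theorem 6.2]) A refutation of $Peb_G[\oplus]$ in length $L$ and clause space $s$ yields a black-white pebbling in time $O(L)$ and space $O(s)$.*
3. *([Nor12, Lemma 2.5]) A derivation of the unit clause $z$ from $Peb_G\setminus\{\overline z\}$ in length $L$, clause space $s$ and constant width yields a refutation of $Peb_G[f]$ in length $O(L)$ and total space $O(s)$.*

The derivations in part 3 are called *bounded labelled pebblings* in [Nor12].

We also use a standard fact about restrictions. Given a refutation of $F$ and a partial assignment $\rho$, there is a refutation of $F{\restriction}_\rho$ of no greater length or clause space in which every clause is contained in the restriction of an original clause not satisfied by $\rho$.

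### 3.2 Graph Terminology and Notation

Predecessors and successors are always immediate. Paths are directed and may consist of one vertex.

**Definition 3.2 (Layout).** A *layout* of a DAG $H$ identifies its vertices with the *positions* $1,\dots,N$, not necessarily in topological order. The *span* of $v$ is the smallest interval containing $v$ and its successors. We write $\mathrm{cut}(x)$ for the set of vertices whose span contains $x$, and $\mathrm{cut}(X)=\bigcup_{x\in X}\mathrm{cut}(x)$. The *width* of the layout is $\max_x|\mathrm{cut}(x)|$.

Note that $\{x\}\cup pred(x)\subseteq\mathrm{cut}(x)$. The spans of consecutive vertices on a path intersect, so their union is an interval. This gives the following.

**Observation 3.3.** *A path that meets $\mathrm{cut}(x)$ and $\mathrm{cut}(x')$ meets $\mathrm{cut}(x'')$ for every $x''$ between $x$ and $x'$.*

### 3.3 Pebbling Technicalities

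Time $t$ refers to the configuration after move $t$.

**Lemma 3.4.** *Suppose that $G$ has a black-white pebbling in time $T$ and space $s$. Then there is a DAG $H$ with at most $T$ vertices, a layout of width at most $s$, and a vertex $z'$ such that any black pebbling of $H$ ending with a single pebble on $z'$ yields a black pebbling of $G$ in no more time or space.*

*Proof.* The vertices of $H$ are the pairs $(v,I)$, where $I$ is a maximal time interval during which $v$ holds a pebble. The *critical time* of $(v,I)$ is $\min I$ if this pebble is black and $\max I$ if it is white. By the rules of the game, every $u\in pred(v)$ holds a pebble at the critical time. Draw an edge to $(v,I)$ from the pair $(u,I')$ for which $I'$ contains that time. The graph $H$ is acyclic, since its edges project to edges of $G$.

Order the vertices by critical time, breaking ties arbitrarily. The critical times of $(u,I')$ and of all its successors lie in $I'$. So if $(u,I')\in\mathrm{cut}(x)$, then $I'$ contains the critical time of $x$. Hence the width is at most $s$.

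Let $z'$ be the last pair for $z$. Given a black pebbling of $H$, keep a pebble on $v$ exactly when some pair $(v,I)$ has one. This is a legal black pebbling of $G$. ∎

The next observation is immediate from the rule for placing black pebbles.

**Observation 3.5.** *Suppose that in a black pebbling a path is empty at time $\sigma$, and that its last vertex holds a pebble at some time in $[\sigma,\tau]$. Then the vertices of the path receive their first pebbles after $\sigma$ in the order of the path, all within $(\sigma,\tau]$.*

## 4 Black Pebblings of Graphs with Narrow Layouts

By Lemma 3.4, the simulations reduce to the following statement.

**Theorem 4.1.** *Let $H$ have $N\ge2$ vertices and a layout of width at most $s$. A black pebbling can reach a single pebble on any given vertex*

1. *in time $O(N^{2+\epsilon})$ and space $O(s^2)$, for any fixed $\epsilon>0$;*
2. *in time $2(3N)^{1+\kappa}$ and space $O(Ks\log N)$, for any integer $K\ge4$, where $\kappa=\log(6(K+s+1))/\log(K/2)$.*

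Fix $H$ and its layout. Also fix a topological order $\prec$, which is unrelated to the order $<$ of the positions.

### 4.1 Tasks and Weights

For $A\subseteq[N]$ and $x\in[N]$, the *task* $(A,x)$ is to black-pebble the induced subgraph $H[A]$, starting from the empty configuration and ending with pebbles exactly on $A\cap\mathrm{cut}(x)$. The *cost* of a solution is its number of placements.

Given a base $\beta>1$, define the *weights*
$$
\mu_A(x)=\begin{cases}\beta^{|A\cap\mathrm{cut}(x)|}&\text{if }x\in A,\\0&\text{otherwise,}\end{cases}
\qquad\qquad \mu(A)=\sum_x\mu_A(x).
$$
These are monotone in $A$, and $\beta|A|\le\mu(A)\le N\beta^s$.

Suppose that, while working in $H[A]$, we have pebbles on $P$ and want to add pebbles on a set $Y\subseteq A\cap\mathrm{cut}(x')$. We call this *fetching* $Y$. The *cone* $C$ of the fetch consists of the vertices that have a path in $H[A]$ to $Y$ avoiding $P$. Its *interior* $C^\circ$ is $C$ without its $\prec$-largest vertex, or the empty set if $C$ is empty.

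**Lemma 4.2.** *One can go from $P$ to $P\cup Y$ by solving at most two tasks on the set $C^\circ$ and making at most one further placement. At most $|P|+1$ pebbles are held outside $C^\circ$.*

*Proof.* If $C$ is empty, then $Y\subseteq P$. Otherwise the largest vertex $y$ of $C$ belongs to $Y$. Every predecessor in $A$ of a vertex of $C$ lies in $C^\circ\cup P$. Hence any pebbling of $H[C^\circ]$ can be carried out in $H[A]$ while $P$ stays pebbled.

Solve $(C^\circ,y)$. Since $pred(y)\subseteq\mathrm{cut}(y)$, we can now pebble $y$. Clear $C^\circ$, solve $(C^\circ,x')$, and remove the pebbles on $C^\circ\setminus Y$. Since $Y\setminus P\subseteq C\cap\mathrm{cut}(x')$, the result is $P\cup Y$. ∎

A *gap* of $X\subseteq[N]$ is a maximal interval in $[N]$ disjoint from $X$.

**Lemma 4.3.** *Let $\mu(A)\le K\Delta$, where $K$ is a positive integer and $\Delta>0$. There is a random set $X$ of at most $K$ positions such that every gap of $X$ has $\mu_A$-weight at most $\Delta$, and $\Pr[x\in X]\le\mu_A(x)/\Delta$ for every $x$.*

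*Proof.* Assign to the positions consecutive half-open subintervals of $[0,K\Delta)$, of lengths $\mu_A(1),\dots,\mu_A(N)$. Choose $\theta$ uniformly from $[0,\Delta)$. Let $X$ consist of the positions whose subinterval contains one of $\theta,\theta+\Delta,\dots,\theta+(K-1)\Delta$. ∎

### 4.2 A Strategy That Stores Two Cuts

**Lemma 4.4.** *Let $\beta\ge6$ be an integer and put $\kappa=\log12/\log(\beta/3)$. For every real $M\ge1$, a task $(A,x^*)$ with $\mu(A)\le M$ has a solution of cost at most $M^{1+\kappa}$ and space at most $3s\log M/\log(\beta/3)$.*

*Proof.* We use induction on $\lfloor\log M/\log(\beta/3)\rfloor$. If $M<\beta/3$, then $A$ is empty. Otherwise put $M'=3M/\beta\ge1$.

We may assume that every vertex of $A$ has a path in $H[A]$ to $A\cap\mathrm{cut}(x^*)$. Indeed, the vertices with this property form a set that is closed under predecessors in $A$, contains the target, and has no greater weight.

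By Lemma 4.3, choose at most $\beta$ positions all of whose gaps have weight at most $M/\beta$. Call these positions, together with $0$, $x^*$ and $N+1$, *marks*, and set $\mathrm{cut}(0)=\mathrm{cut}(N+1)=\emptyset$. We maintain marks $l<x^*<r$ and pebbles exactly on
$$P=A\cap(\mathrm{cut}(l)\cup\mathrm{cut}(r)),$$
starting with $l=0$ and $r=N+1$.

Let $l'$ be the next mark after $l$, and let $r'$ be the last mark before $r$. Thus $l'\le x^*\le r'$. In each round we either replace $l$ by $l'$ or replace $r$ by $r'$. We do this by fetching the vertices of $A$ in the new cut and discarding the pebbles that are no longer required. When $l$ or $r$ reaches $x^*$, we keep only $A\cap\mathrm{cut}(x^*)$ and stop. There are at most $\beta+1$ rounds.

We claim that one of the two possible fetches has $\mu(C^\circ)\le M'$. This is clear if $A\cap\mathrm{cut}(l')$ or $A\cap\mathrm{cut}(r')$ is empty. Otherwise let $y_L$ and $y_R$ be the $\prec$-largest vertices of these two sets. By symmetry assume $y_L\preceq y_R$, and consider the fetch of $A\cap\mathrm{cut}(l')$.

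First, its cone lies strictly between $l$ and $r$. By Observation 3.3, a path in $H[A]$ from any other position to $\mathrm{cut}(l')$ meets $P$.

Second, every vertex of the cone is $\preceq y_L$, so every vertex of $C^\circ$ is $\prec y_L$. On the other hand, $y_L$ and $y_R$ both have paths in $H[A]$ to $\mathrm{cut}(x^*)$, and all vertices on these paths are $\succeq y_L$. By Observation 3.3, for every $x\in[l',r']$ one of the two paths meets $\mathrm{cut}(x)$. So $A\cap\mathrm{cut}(x)$ contains a vertex outside $C^\circ$, and
$$\mu_{C^\circ}(x)\le\mu_A(x)/\beta\qquad\text{for all }x\in[l',r'].$$
The open intervals $(l,l')$ and $(r',r)$ each have weight at most $M/\beta$. Therefore $\mu(C^\circ)\le3M/\beta$, as claimed.

By Lemma 4.2 and induction, the total cost is at most
$$(\beta+1)\bigl(2M'^{\,1+\kappa}+1\bigr)\le4\beta M'^{\,1+\kappa}=(\beta/3)^{1+\kappa}M'^{\,1+\kappa}=M^{1+\kappa}.$$
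At most $2s+1\le3s$ pebbles are held outside the current recursive call, which gives the space bound. ∎

### 4.3 A Strategy That Resamples Its Cuts

**Lemma 4.5.** *Let $K\ge4$ and $R\ge1$ be integers, let $\beta=1+1/R$, and put $\kappa=\log(6(K+R+1))/\log(K/2)$. For every real $M\ge1$, a task $(A,x^*)$ with $\mu(A)\le M$ has a solution of cost at most $M^{1+\kappa}$ and space at most $3Ks\bigl(1+\log M/\log(K/2)\bigr)$.*

*Proof.* We use induction on $\lfloor\log M/\log(K/2)\rfloor$. If $M<K/2$, pebble all of $A$ in topological order and then remove the unwanted pebbles. This meets both bounds because $|A|\le M$. Otherwise put $\Delta=M/K$ and $M'=2\Delta\ge1$.

*Phases.* List $A$ as $a_1\prec\dots\prec a_{|A|}$ and let $A_t=\{a_1,\dots,a_t\}$. Set $t_0=0$. As long as $t_j<|A|$, let $t_{j+1}$ be the least $t$ with $\mu(A_t)>\mu(A_{t_j})+\Delta$, or $|A|$ if there is no such $t$. The sequence ends with $t_p=|A|$ for some $p\le K$. For $j<p$ write
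$$A_j^-=A_{t_j},\qquad A_j^+=A_{t_{j+1}-1},\qquad\text{so that}\qquad\mu(A_j^+)-\mu(A_j^-)\le\Delta.$$

*Choice of cuts.* Fix $j<p$, and let $\nu(x)=|(A_j^+\setminus A_j^-)\cap\mathrm{cut}(x)|$. For every $x$ we have
$$\mu_{A_j^+}(x)\ge\mu_{A_j^-}(x)\,\beta^{\nu(x)}\ge\mu_{A_j^-}(x)\bigl(1+\nu(x)/R\bigr).$$
Summing over $x$ gives $\sum_x\mu_{A_j^-}(x)\,\nu(x)\le R\Delta$. So for the random set $X$ that Lemma 4.3 provides for $A_j^-$, the expectation of $\sum_{x\in X}\nu(x)$ is at most $R$. Hence there is a set $X_j$ of at most $K$ positions such that

- (i) at most $R$ vertices of $A_j^+\setminus A_j^-$ lie in $\mathrm{cut}(X_j)$;
- (ii) every gap of $X_j$ has $\mu_{A_j^+}$-weight at most $2\Delta$.

For (ii), note that a gap has weight at most $\Delta$ with respect to $A_j^-$, and that the total weight grows by at most $\Delta$. Finally, put $X_p=\{x^*\}$.

*The strategy.* Phase $j$, for $0\le j<p$, starts with pebbles exactly on $A_{t_j}\cap\mathrm{cut}(X_j)$. This set is empty for $j=0$. The phase has three steps.

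1. In order of increasing $t$, fetch each vertex $a_t\in\mathrm{cut}(X_j)$ with $t_j<t\le t_{j+1}$.
2. For each $x\in X_{j+1}$, fetch $A_{t_{j+1}}\cap\mathrm{cut}(x)$.
3. Remove all pebbles outside $\mathrm{cut}(X_{j+1})$.

After the last phase the task is solved. By (i), each phase makes at most $R+1+K$ fetches.

*Weights of the fetches.* We show that each interior $C^\circ$ is a subset of $A_j^+$ lying in a single gap of $X_j$. By (ii), this gives $\mu(C^\circ)\le M'$.

When $a_t$ is fetched in step 1, we have $C^\circ\subseteq A_{t-1}\subseteq A_j^+$. All of $A_{t-1}\cap\mathrm{cut}(X_j)$ is pebbled, so $C^\circ$ is disjoint from $\mathrm{cut}(X_j)$. Every $u\in C^\circ$ has a path within $C^\circ$ to a predecessor of $a_t$, and hence to $\mathrm{cut}(a_t)$. By Observation 3.3, no point of $X_j$ lies between the positions $u$ and $a_t$, endpoints included.

In step 2 we have $C\subseteq A_{t_{j+1}}$, and therefore $C^\circ\subseteq A_j^+$. All of $A_{t_{j+1}}\cap\mathrm{cut}(X_j)$ is pebbled, so $C$ is disjoint from $\mathrm{cut}(X_j)$. Every $u\in C$ has a path within $C$ to $\mathrm{cut}(x)$. Again, no point of $X_j$ lies between $u$ and $x$.

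*Cost and space.* By Lemma 4.2 and induction, the cost is at most
$$K(K+R+1)\bigl(2M'^{\,1+\kappa}+1\bigr)\le3K(K+R+1)M'^{\,1+\kappa}=(K/2)^{1+\kappa}M'^{\,1+\kappa}=M^{1+\kappa}.$$
At most $2Ks+1\le3Ks$ pebbles are held outside the current recursive call, which gives the space bound. ∎

### 4.4 Proofs of the Simulation Theorems

*Proof of Theorem 4.1.* To pebble $v$, solve the task $([N],v)$ and remove all other pebbles. The time is at most twice the cost.

For part 2, apply Lemma 4.5 with $R=s$ and $M=3N\ge N(1+1/s)^s$.

For part 1, assume $\epsilon\le1$ and put $\delta=\epsilon/4$ and $M=N^{1+\delta}$. Fix an integer $b\ge9$, depending only on $\delta$, such that $\log12/\log(b/3)\le\delta$ and $\log36/\log(b/2)\le\delta$.

*Case 1: $N^\delta\ge b^s$.* Apply Lemma 4.4 with $\beta=\lfloor N^{\delta/s}\rfloor\ge b$. Then $N\beta^s\le M$ and $\kappa\le\delta$, so the cost is at most $N^{(1+\delta)^2}\le N^{1+\epsilon}$. Since $\beta\ge9$, we have $\beta/3\ge(\beta+1)^{1/4}\ge N^{\delta/(4s)}$. The space is therefore at most $12(1+\delta)s^2/\delta$.

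*Case 2: $N^\delta<b^s$.* Now $\log N=O(s)$. Apply Lemma 4.5 with $R=\lceil s/(\delta\ln N)\rceil$ and $K=bR$. Then $\beta^s\le e^{s/R}\le N^\delta$, so $N\beta^s\le M$. Since $K+R+1\le3K$,
$$\kappa\le\frac{\log(18K)}{\log(K/2)}=1+\frac{\log36}{\log(K/2)}\le1+\delta.$$
The cost is at most $N^{(1+\delta)(2+\delta)}\le N^{2+\epsilon}$. The space is $O(Rs\log N)=O(s^2+s\log N)=O(s^2)$. ∎

*Proofs of Theorems 1.4 and 1.5 and Corollary 1.6.* Apply Theorem 4.1 to the graph from Lemma 3.4, ignoring the trivial case of a single vertex. Part 1 gives Theorem 1.4. Corollary 1.6 then follows from parts 1 and 2 of Lemma 3.1.

For Theorem 1.5(1), use part 2 with $K=\max\{K_0,\lceil s^a\rceil\}$. Then $K+s+1\le3K^{1/a}$, so $\kappa\le1/a+\epsilon$ if the constant $K_0$ is large enough. For Theorem 1.5(2), take $K=\max\{4,\lceil\log T\rceil\}$ and use $s\le T$. ∎

### 4.5 Horn Formulas and Pathwidth

An *implicational refutation* is defined like a resolution refutation, except that its lines are arbitrary formulas and any consequence of the current configuration may be inferred. Its *variable space* is the largest number of distinct variables in a configuration. For $Peb_G$, this measure was related to black-white pebbling in [Ben09].

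**Corollary 4.6.** *If a Horn formula of bounded width has an implicational refutation in length $L$ and variable space $s$, then it has a unit resolution refutation in length $O(L^{2+\epsilon})$ and total space $O(s^2)$.*

*Proof.* Give each variable a fresh name for each maximal time interval during which it occurs in memory. All inferences remain sound, so the renamed downloaded clauses form an unsatisfiable Horn formula. Unit propagation refutes this formula.

Let the vertices of $H$ be the conflict clause and, for each propagated variable, the clause that propagated it. Draw edges from the clause that propagated $x$ to those vertices that contain $\overline x$. Order the vertices by download time. A clause that propagates $x$ can lie in the cut at a position only if $x$ is in memory at the corresponding time. Hence the width is at most $s+1$.

Pebble the conflict clause using Theorem 4.1. Keep in memory, under their original names, the unit clauses propagated by the pebbled vertices. Each placement takes one download and a bounded number of unit resolutions. ∎

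**Corollary 4.7.** *A single-sink DAG of size $n$, bounded indegree and undirected pathwidth $p\ge1$ has a black pebbling in time $O(n^{2+\epsilon})$ and space $O(p^2)$.*

*Proof.* Order the vertices by their first bag in a path decomposition. If $u\in\mathrm{cut}(x)$, then $u$ or one of its successors belongs to the first bag of $x$. So the layout has width $O(p)$, and Theorem 4.1 applies. ∎

## 5 Separation of Black Pebbling and Resolution

We now construct the graphs for part 1 of Theorem 1.8.

**Definition 5.1 (The graph $\Gamma(m,k,h)$).** Let $m\ge4$, $k\ge2$ and $h\ge1$. There are $mk^h$ *columns*. For $0\le j\le h$, they are divided into consecutive *$j$-blocks* of $mk^j$ columns each. For $j\ge1$, a $j$-block contains $k$ blocks of level $j-1$, its *children*.

The vertices of a $0$-block are sources $o_0(x)$, one for each of its columns $x$. For $j\ge1$, a $j$-block $J$ has the following vertices of its own.

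- *Rows.* For $i\in[m]$, row $i$ is a path. It consists of the *gates* $g_{i,0},\dots,g_{i,i-1}$, followed by vertices $r_{i,x}$ for $x\in J$ in increasing order. Write $g_i=g_{i,i-1}$, and let $e_i$ be the last vertex of the row. There are edges $e_{i'}\to g_{i,i'}$ for $1\le i'<i$, and edges $o_{j-1}(x)\to r_{i,x}$.
- *Collectors.* For $x\in J$, the collector of $x$ is a path $c_{1,x},\dots,c_{m,x}$, with edges $r_{i,x}\to c_{i,x}$. Its last vertex is the *output* $o_j(x)$.

Finally, there is a *top path* with one vertex for each column $x$, and this vertex has an incoming edge from $o_h(x)$.

The graph is acyclic and has indegree 2. Its only sink is the end of the top path, and its size is $n=\Theta(hm^2k^h)$.

**Lemma 5.2.** *The graph $\Gamma=\Gamma(m,k,h)$ has a black-white pebbling in space $O(mh)$ that pebbles each vertex once. For fixed $f$, the formula $Peb_\Gamma[f]$ has a resolution refutation in length $O(2^hn)$ and total space $O(mh)$.*

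*Proof.* In both models we define a recursive procedure that *streams* a block. It starts and ends with empty memory, and makes the outputs of the block available from left to right, as black pebbles or as unit clauses. It can be suspended at each output. This is trivial for $0$-blocks. Streaming the $h$-block while advancing along the top path reaches the sink.

In the pebble game, stream a $j$-block as follows. Place white pebbles on $g_1,\dots,g_m$ and stream the children in order. When $o_{j-1}(x)$ is available, advance a black pebble to $r_{i,x}$ in every row, and then run a black pebble through the collector of $x$. At the end, $e_1,\dots,e_m$ are pebbled. For each $i$, run a black pebble along the gates preceding $g_i$ and remove the white pebble from $g_i$. Then clear the block. Each vertex is pebbled once, and each level holds $O(m)$ pebbles.

In resolution we work with $Peb_\Gamma$ and stream the children twice.

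1. During the first pass, maintain the $m$ clauses $g_i\to r_{i,x}$. To advance one of them, resolve the axiom for $r_{i,x}$ with the unit $o_{j-1}(x)$ and, except in the first column, with $g_i\to r_{i,x-1}$. The pass ends with the clauses $g_i\to e_i$.
2. For $i=1,\dots,m$, derive the unit $g_i$ along the gates from the units $e_1,\dots,e_{i-1}$. Then derive $e_i$ from $g_i\to e_i$.
3. During the second pass, start from the units $g_i$ and maintain the units $r_{i,x}$. Derive each output $o_j(x)$ along its collector.

Clauses are erased when they are no longer needed. The width is at most 3, and each level holds $O(m)$ clauses. The length $L_j$ of streaming a $j$-block satisfies $L_0=m$ and $L_j\le2kL_{j-1}+O(m^2k^j)$. Hence $L_h=O(2^hm^2k^h)$. Now apply Lemma 3.1(3). ∎

**Lemma 5.3.** *Every black pebbling of $\Gamma(m,k,h)$ in space at most $mk/8$ takes time at least $(mk/4)^h$.*

*Proof.* Call a block *light* at time $\sigma$ if at most $m/4$ of its own vertices hold pebbles. Call it *served* in $[\sigma,\tau]$ if each of its outputs holds a pebble at some time in this interval. We prove the following by induction on $j$:

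> If a $j$-block $J$ is light at time $\sigma$ and served in $[\sigma,\tau]$, then at least $(mk/4)^j$ placements are made during $(\sigma,\tau]$ on vertices of $J$ and of the blocks inside it.

The $h$-block is light at time 0 and is served during the whole pebbling, so this implies the lemma.

For $j=0$, some source is empty at time $\sigma$ and must receive a pebble.

Let $j\ge1$, and let $i_1<\dots<i_p$ be the rows of $J$ that are empty at time $\sigma$. Then $p\ge3m/4$, and so $p-1\ge m/2$. Since $J$ has at least $m$ columns, the collector of some column $x$ is also empty at time $\sigma$. Apply Observation 3.5 first to this collector and then to row $i_p$. It shows that $r_{i_p,x}$ and all gates of row $i_p$ receive pebbles during $(\sigma,\tau]$. Consequently so do $e_{i_1},\dots,e_{i_{p-1}}$.

For $q<p$, let $\sigma_q$ and $\tau_q$ be the first times after $\sigma$ at which $g_{i_q}$ and $e_{i_q}$, respectively, hold pebbles. Then $\sigma<\sigma_q<\tau_q\le\tau$. For $q+1<p$, row $i_{q+1}$ is empty at time $\sigma$ and has a gate with predecessor $e_{i_q}$, so $\tau_q<\sigma_{q+1}$. The $p-1$ intervals $[\sigma_q,\tau_q]$ are therefore disjoint.

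During $(\sigma_q,\tau_q]$, every vertex $r_{i_q,x'}$ with $x'\in J$ receives a pebble, and $o_{j-1}(x')$ holds a pebble at that time. So every child of $J$ is served in $[\sigma_q,\tau_q]$. At time $\sigma_q$ there are at most $mk/8$ pebbles on the graph, so at least $k/2$ children are light.

Apply the induction hypothesis to each of these children in each interval. The placements counted are distinct, because they occur either on different vertices or in disjoint intervals. Their number is at least $(m/2)(k/2)(mk/4)^{j-1}=(mk/4)^j$. ∎

## 6 Separation of Resolution and Black-White Pebbling

### 6.1 Proof of Theorem 1.9

**Definition 6.1 (The graph $G^{\langle D\rangle}$).** The sink $z$ of $G$ has one *copy*, and every other vertex has $D$ copies. A copy of $v$ is a path. It begins with a source, which is followed by one vertex for each copy of each predecessor of $v$. That vertex has an incoming edge from the last vertex of the corresponding copy. We call $v$ the *owner* of the vertices in its copies.

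In particular, the copies of a source are single vertices, and all other copies are longer. The bounds on size and indegree are immediate.

For part 1, represent a pebble on $v$ by pebbles of the same colour on the last vertices of all copies of $v$. To simulate a black placement or a white removal, run a black pebble along each copy in turn. This takes $O(D^2)$ moves and two extra pebbles.

We turn to part 2, and write $G'=G^{\langle D\rangle}$.

**Making the refutation narrow.** Independently for each vertex of $G'$, choose one of its two variables at random and give it a random value. This turns $Peb_{G'}[\oplus]$ into $Peb_{G'}$, up to renaming and negating variables. A clause that mentions variables of at least $D$ vertices is left unsatisfied with probability at most $(3/4)^D$. Since $L<(4/3)^D$, some restriction satisfies all such clauses in the refutation. We obtain a refutation of $Peb_{G'}$ in length at most $L$, clause space at most $S$ and width less than $D$.

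Append an ownerless vertex $\bot$ after the sink of $G'$, and regard it as the constant false. By induction over the refutation, every clause has the form $W\to y$, where $y$ is a vertex or $\bot$, and $W$ is a set of proper ancestors of $y$ with $|W|<D$.

**The pebbling.** A clause *touches* the owners of its variables. At each step, let $U\subseteq V(G)$ consist of $z$, the vertices touched by clauses in memory, and their predecessors. Then $|U|\le1+3(D-1)S\le3DS$.

After each step we remove the pebbles outside $U$. We then place black pebbles on vertices of $U$ for as long as this is possible. Thus every unpebbled vertex of $U$ has an unpebbled predecessor.

The set $U$ grows only at downloads, each time by $O(1)$ vertices. A vertex is pebbled at most once during each stay in $U$. Hence the pebbling has time $O(L)$ and space at most $3DS$. It remains to show that $z$ receives a pebble.

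A *witness* for a clause $W\to y$ is a path that begins with an entire copy, ends in $y$, avoids $W$, and contains no vertex whose owner is pebbled.

**Lemma 6.2.** *No clause in memory ever has a witness.*

*Proof.* We use induction over the steps. Placing pebbles cannot create witnesses.

*Download.* For an axiom $pred(y)\to y$, the only path to $y$ that avoids $pred(y)$ is $y$ itself. This is an entire copy only if the owner of $y$ is a source of $G$. That source belongs to $U$, and so it is pebbled.

*Inference.* Suppose that $W\to y$ is derived from $W_1\to y$ and $W_2\to x$, where $x\in W_1$ and $W=(W_1\setminus\{x\})\cup W_2$. The set $U$ does not change. Let $Q$ be a witness for the new clause, beginning with a copy of $v$.

We first arrange that $x$ is not in the initial copy of $Q$. If it is, then $v\in U$. Since $v$ is unpebbled, it has an unpebbled predecessor $u$. As $|W|<D$, some copy of $u$ avoids $W$. Traverse that copy, follow its edge into the initial copy of $Q$, and continue along $Q$. This is again a witness, and its initial copy does not contain $x$.

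Now, if $Q$ avoids $x$, it is a witness for $W_1\to y$. Otherwise its initial segment up to $x$ is a witness for $W_2\to x$. Both alternatives contradict the induction hypothesis.

*Erasure.* Suppose that a remaining clause $W\to y$ has a witness $Q$ after the step. Vertices that remain in $U$ have not lost their pebbles. It therefore suffices to find a witness all of whose owners are in $U$, since it would have been a witness before the step.

If the clause touches all owners on $Q$, then $Q$ itself will do. Otherwise let $q$ be the last vertex of $Q$ with an owner $v$ that the clause does not touch. Then $q\ne y$, and the next vertex of $Q$ is $\bot$ or has a touched owner. So $q$ is the last vertex of its copy, and $v$ is either $z$ or a predecessor of a touched vertex. Hence $v\in U$. The copy containing $q$ avoids $W$, because $v$ is not touched. This copy, followed by the rest of $Q$, is the required witness. ∎

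At the end, the empty clause $\emptyset\to\bot$ is in memory. The copy of $z$ followed by $\bot$ is not a witness for it, so $z$ is pebbled. Removing the other pebbles completes the proof of Theorem 1.9. ∎

### 6.2 Proof of Theorem 1.8

Let $m$ tend to infinity and put $D=\lceil\log^2m\rceil$. The first family consists of the graphs $\Gamma=\Gamma(m,k,h)$ and the second of the graphs $\Gamma^{\langle D\rangle}$, with $k$ and $h$ chosen below.

By Lemma 5.2 and Theorem 1.9(1), both families have black-white pebblings in linear time. We take $s=\Theta(mh)$ for the first family and $s=\Theta(Dmh)$ for the second. We will have $2^h=m^{o(1)}$, so Lemma 5.2 also gives the refutations claimed in part 1.

In both settings we will check that $3DS\le mk/8$ for large $m$. Lemma 5.3 then gives the lower bound $(mk/4)^h$ in part 1. In part 2, Theorem 1.9(2) and Lemma 5.3 show that a refutation in clause space $S$ has length at least
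$$\min\bigl\{(4/3)^D,\ \Omega\bigl((mk/4)^h\bigr)\bigr\},\qquad\text{where }(4/3)^D=m^{\Omega(\log m)}.$$

*Setting (A).* Choose constants $a'>a$ and $h$ such that
$$\frac{(1+a')h}{2+a'h}>1+\frac1a-\epsilon,$$
and let $k=\lceil m^{a'}\rceil$. In both families $n=m^{2+a'h+o(1)}$ and $s=m^{1+o(1)}$. Hence $3DS=m^{1+a+o(1)}\le mk/8$. Both lower bounds are $\Omega(m^{(1+a')h})$, which exceeds $n^{1+1/a-\epsilon}$ for large $m$.

*Setting (B).* We may assume that $c$ is an integer. Let $k=\lceil\log m\rceil^{c+6}$ and $h=\lfloor\log m/\log k\rfloor=\Theta(\log m/\log\log m)$. In both families $n=m^{3+o(1)}$ and $s=O(m\log^3m)$. Hence $3DS=O(m\log^{c+5}m)\le mk/8$. Both lower bounds are $m^{\Omega(h)}=n^{\Omega(\log n/\log\log n)}$. ∎

## 7 Concluding Remarks

Black pebbling, resolution on pebbling contradictions and black-white pebbling are polynomially equivalent in simultaneous time and space. When the space must be nearly preserved, they form a strict hierarchy, and the gap at each of its two steps is essentially as large as the gap between its ends. Our separations concern time and space together and do not address the questions about space alone in [Nor12].

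The lower bounds use pebblings whose space is polynomial in their time. At the other extreme, Case 1 in the proof of Theorem 4.1 gives time $N^{1+\epsilon}$ whenever $s$ is at most a small constant times $\log N$.

**Open Question 1.** *What is the optimal time for a simulation in space $O(s^2)$ when $s$ is polylogarithmic in $T$? Can the $\epsilon$ in Theorem 1.4 be removed in general?*

Corollary 4.7 relies on the linear structure of a path decomposition. For tree decompositions some dependence on $\log n$ is unavoidable, as binary trees show.

**Open Question 2.** *Does every DAG of size $n$, bounded indegree and treewidth $w$ have a black pebbling in polynomial time and space $O(w^2+w\log n)$?*
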